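\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{The Abhyankar-Jung Theorem for smooth projective families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a projective scheme over $\K[[X_1,\ldots,X_n]]$, smooth outside $X_1\cdots X_r=0$, where $\K$ is algebraically closed of characteristic zero. If $Y$ is finite, its points are fractional power series by the Abhyankar-Jung Theorem. We prove that in any relative dimension $Y$ has a point with fractional power series coordinates, provided that its generic fibre has a good minimal model. For algebraic families over a surface we treat uniruled fibres as well.

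These results come from a semistable reduction theorem in which the base is not blown up: after a substitution of powers, a relative minimal model of such a family is flat and has semi-log canonical fibres.
\end{abstract}
\maketitle

\section{Introduction}

Fix an algebraically closed field $\K$ of characteristic zero and integers $0\le r\le n$, $n\ge1$. For $q\ge 1$ put
$$
\K[[X^{1/q}]]=\K[[X_1^{1/q},\ldots,X_r^{1/q},X_{r+1},\ldots,X_n]].
$$
We say that a projective scheme $Y$ over $\K[[X]]$ is \emph{quasi-ordinary} if it is smooth and surjective over the complement of $X_1\cdots X_r=0$. The basic example is a hypersurface $F(X;Z_1,\ldots,Z_N)=0$, where $F$ is a form in $Z$ whose discriminant is a monomial in $X_1,\ldots,X_r$ times a unit. A \emph{Puiseux point} of $Y$ is a point over $\Frac\K[[X^{1/q}]]$ for some $q$.

The Abhyankar-Jung Theorem says that in relative dimension zero all points of the generic fibre are Puiseux points. We extend it to arbitrary relative dimension. One cannot simply cut $Y$ by hyperplanes, since this creates new components of the discriminant.

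Recall that a variety has a \emph{good minimal model} if it is birational to a projective variety with terminal singularities and semiample canonical class.

\begin{theorem}\label{main}
Let $Y$ be quasi-ordinary over $\K[[X]]$. If a component of its geometric generic fibre has a good minimal model, then $Y$ has a Puiseux point.
\end{theorem}

Good minimal models exist for varieties of general type \cite{BCHM} and for non-uniruled varieties of dimension at most three. According to the recent preprints \cite{O}, \cite{LA} on the abundance conjecture, they exist for \emph{all} non-uniruled varieties, so that the hypothesis only excludes uniruled fibres. We keep the hypothesis in our statements, and no proof below depends on these preprints. It holds trivially in the following case.

\begin{corollary}\label{forms}
Let $F\in\K[[X]][Z_1,\ldots,Z_N]$ be a form of degree $d\ge N\ge2$ whose discriminant is $X_1^{\alpha_1}\cdots X_r^{\alpha_r}$ times a unit. Then $F$ has a non-trivial zero in $\K[[X^{1/q}]]^N$ for some $q$. The same holds for a system of fewer than $N$ forms, of degrees $d_i$ with $\sum d_i\ge N$, that defines a smooth complete intersection over the complement of $X_1\cdots X_r=0$.
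\end{corollary}

To include uniruled fibres we use the maximal rationally connected fibration \cite[IV.5]{K1}. Its target, the \emph{rational quotient}, is not uniruled \cite{GHS}. Hence, by the preprints just quoted, the hypothesis of the next theorem is always satisfied. We write $\K\langle X\rangle$ for the ring of algebraic power series.

\begin{theorem}\label{jung}
Let $Y$ be quasi-ordinary over $\K\langle X\rangle$. Assume that the rational quotient of a component of its geometric generic fibre has a good minimal model. Then for some $q$ the following hold.
\begin{enumerate}
\item $Y$ contains a smooth projective geometrically rationally connected subvariety defined over $\Frac\K\langle X^{1/q}\rangle$.
\item If $n=2$, then $Y$ has a section over $\K\langle X^{1/q}\rangle[(X_1\cdots X_r)^{-1}]$.
\end{enumerate}
\end{theorem}

Parusi\'nski and Rond \cite{PR} prove the Abhyankar-Jung Theorem by showing that a suitably rescaled quasi-ordinary polynomial has a non-degenerate limit at the origin, and then applying the Implicit Function Theorem. We follow the same plan, with the minimal model program in place of the rescaling.

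Let $B$ be a connected complex affine variety with an \'etale map $X=(X_1,\ldots,X_n):B\to\A^n$ whose image contains $0$. Put $D=\{X_1\cdots X_r=0\}$ and $U=B\setminus D$, and let $B_q\to B$ be obtained by adjoining $X_1^{1/q},\ldots,X_r^{1/q}$.

\begin{theorem}\label{model}
Let $Q\to B$ be a projective surjective morphism with connected fibres, such that $Q$ is smooth and the preimage of $D$ has simple normal crossings support. Assume that
\begin{enumerate}
\item a very general fibre of $Q\to B$ has a good minimal model;
\item there are a smooth projective morphism $Y\to U$ and a dominant rational map $\tau:Y\dashrightarrow Q$ over $B$.
\end{enumerate}
Let $q$ be a common multiple of the multiplicities of the components of the fibres of $Q$ over the generic points of $D$. Then a resolution of $Q\times_BB_q$ has a good minimal model $Z\to B_q$, and every such model is flat with reduced, semi-log canonical fibres.
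\end{theorem}

Thus the exponent $q$ is determined in codimension one, and nothing has to be done over the deeper strata of $D$.

The case of relative dimension zero is due to Jung \cite{J} for $n=2$ and to Abhyankar \cite{Ab} in general, and we use it below. De Jong and Oort \cite{dJO} proved an extension theorem without blow-ups for stable curves, and Faltings and Chai \cite{FC} proved one for semi-abelian schemes. For fibres with torsion canonical class, our main estimate amounts to the known behaviour of the moduli part in the canonical bundle formula \cite{Kw}, \cite{Am}. For arbitrary families, Abramovich and Karu \cite{AK} obtain flat models with reduced fibres, and their canonical and minimal models are studied in \cite{Ka}, \cite{Fu}. That construction needs an alteration of the base, so it does not produce Puiseux points. Theorem \ref{jung}(2) is a local counterpart of the symplectic results of Pieloch \cite{Pi} on families over $\A^1$ and $\G_m$.

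Theorem \ref{model} is proved in Section \ref{proof}. We bound the fibre integrals of a pluricanonical form near general points of $D$, and show that the bound persists at all points of $D$. For this we extract a root of the form and apply the Higgs field to it repeatedly. The resulting classes have no poles along the extra discriminant created by the root. This construction and this observation go back to Viehweg and Zuo \cite{VZ}, see also \cite{PS}, \cite{PTW}. We combine them with a Hartogs argument. In Section \ref{applications} we deduce Theorems \ref{main} and \ref{jung}; as in \cite{PR}, the passage to formal series uses approximation and the Lefschetz principle. Section \ref{toric} gives consequences for families over tori and affine spaces.

\begin{rmk}
We do not know whether every quasi-ordinary $Y$ has a Puiseux point. The cases left open, granting abundance, are those of uniruled fibres with $n\ge3$, or with $n=2$ and non-algebraic coefficients. In particular we do not prove Corollary \ref{forms} for $d<N$.
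\end{rmk}

\noindent\textbf{Notation.}
A good minimal model of a smooth variety over $B$ is a minimal model $Z\to B$ with $K_Z$ semiample over $B$, as in \cite{HX}. It has terminal singularities. The log discrepancy of a prime divisor $E$ over $Z$ is denoted by $A_Z(E)$. For $x\in\C^n$ we write $|x|=|x_1\cdots x_n|$.

\section{Preliminary results}

We start with three known facts.

\begin{lemma}[Lang--Nishimura]\label{LN}
Let $Y$ be proper over a regular local ring $O$. If $Y$ has a point over $\Frac O$, then it has a point over the residue field of $O$.
\end{lemma}

\begin{proof}
Let $t$ be a regular parameter. The valuative criterion for $O_{(t)}$ gives a point over $\Frac(O/t)$. Conclude by induction on $\dim O$.
\end{proof}

\begin{prop}[{\cite[Theorem 2.12]{HX}, with finite generation from \cite{BCHM}}]\label{mmp}
Let $Q\to B$ be a projective surjective morphism of smooth complex quasi-projective varieties. If a very general fibre has a good minimal model, then $Q$ has a good minimal model over $B$.
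\end{prop}

Consider a polarized variation of Hodge structure. Its Hodge bundles $E^{a,b}$ carry the Hodge metric, and a tangent vector $v$ acts by the Higgs field $\theta_v:E^{a,b}\to E^{a-1,b+1}$.

\begin{prop}[Griffiths, Schmid; see {\cite[\S\S3, 7]{Sc}}]\label{hodge}\
\begin{enumerate}
\item For a local holomorphic section $e$ of $E^{a,b}$, the Levi form of $\|e\|^2$ satisfies
$\partial_v\bar\partial_v\|e\|^2\ge-\|\theta_ve\|^2$.
\item If the base is a product of discs and punctured discs, then the operator norm of $\theta_v$ is at most a constant times the Poincar\'e length of $v$.
\end{enumerate}
\end{prop}

Part (1) follows from the curvature formula
$\partial_v\bar\partial_v\|e\|^2=\|\nabla_ve\|^2+\|\theta_v^*e\|^2-\|\theta_ve\|^2$.
Part (2) is the Schwarz lemma for period maps.

The next statement is the Hartogs argument. The set $S$ in it may be arbitrarily singular.

\begin{prop}\label{hartogs}
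Let $P\subset\C^n$ be a polydisc centred at $0$. Let $\Sigma\subset S\subsetneq P$ be closed analytic subsets, with $\{x_1\cdots x_n=0\}\subset S$ and $\Sigma$ of codimension at least two in $P$. Let $\sigma$ be a holomorphic section of a Hodge bundle of a polarized variation of Hodge structure on $P\setminus S$. Denote by $\theta_i$ the Higgs field along $x_i\partial/\partial x_i$, and put
$$
N_j=\sum_{i_1,\ldots,i_j}\|\theta_{i_1}\cdots\theta_{i_j}\sigma\|^2,\qquad j\ge0 .
$$
Suppose that, for all $j$ and all $\e>0$, the function $|x|^\e N_j$ is bounded near every point of $P\setminus\Sigma$. Then each of these functions is bounded near $0$.
\end{prop}

\begin{proof}
We use descending induction on $j$, starting from the fact that $N_j=0$ for large $j$. Fix $\e>0$, and suppose that $|x|^\e N_{j+1}\le C$ on $P'\setminus S$, where $P'\subset P$ is a polydisc centred at $0$ of radius at most one.

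For $v=\sum v_i\partial/\partial x_i$ we have $\theta_v=\sum(v_i/x_i)\theta_i$. Apply Proposition \ref{hodge}(1) to local branches of the sections $(x_1\cdots x_n)^\e\,\theta_{i_1}\cdots\theta_{i_j}\sigma$. Summing, and using the Cauchy--Schwarz inequality, we get on $P'\setminus S$
$$
\partial_v\bar\partial_v\big(|x|^{2\e}N_j\big)\ge-|x|^{2\e}N_{j+1}\sum_i\frac{|v_i|^2}{|x_i|^2}\ge-C\sum_i|x_i|^{\e-2}|v_i|^2 .
$$
Since $\partial_v\bar\partial_v|x_i|^\e=\frac{\e^2}{4}|x_i|^{\e-2}|v_i|^2$, the function
$$
\psi=|x|^{2\e}N_j+4C\e^{-2}\sum_i|x_i|^\e
$$
is plurisubharmonic on $P'\setminus S$. It is bounded near each point of $P'\setminus\Sigma$, so it extends to a plurisubharmonic function on $P'\setminus\Sigma$. Plurisubharmonic functions extend across analytic sets of codimension at least two \cite{GR}. Hence $\psi$ extends to $P'$ and is bounded above near $0$. So is $|x|^{2\e}N_j$, and $\e$ was arbitrary.
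\end{proof}

We also need the following standard property of log canonical pairs.

\begin{lemma}\label{reduced}
Let $g:Z\to B$ be a surjective morphism from a terminal variety to a smooth one. Let $x_1,\ldots,x_n$ be regular parameters at $b\in B$, and let $H$ be the divisor of $x_1\cdots x_n$ on $Z$. If $(Z,H)$ is log canonical near $Z_b$, then $g$ is flat along $Z_b$, and $Z_b$ is reduced and semi-log canonical.
\end{lemma}

\begin{proof}
We work near $Z_b$. Let $\fa=(x_1,\ldots,x_n)\cO_Z$. For every prime divisor $E$ over $Z$ we have $A_Z(E)>0$ and
$$
A_Z(E)\ge\ord_EH\ge n\ord_E\fa .
$$
The multiplier ideal $\cJ(\fa^c)$ consists of the functions $h$ with $\ord_Eh+A_Z(E)>c\ord_E\fa$ for all $E$. Therefore $\cJ(\fa^c)=\cO_Z$ for $c<n$, and $\cJ(\fa^n)$ is radical.

Skoda's theorem, which is valid on $Z$, says that $\cJ(\fa^c)=\fa\cdot\cJ(\fa^{c-1})$ whenever $\fa$ has a reduction with $c$ generators \cite[\S9.6]{La}. For $c=n$ it gives $\fa=\cJ(\fa^n)$, so $Z_b$ is reduced. If a component of $Z_b$ had codimension $c<n$, then near its generic point $\fa$ would have a reduction with $c$ generators, and we would get $\cO_Z=\cJ(\fa^c)\subset\fa$. Hence $Z_b$ has pure codimension $n$. As $Z$ is Cohen--Macaulay, $g$ is flat along $Z_b$. The last assertion follows by adjunction \cite[Theorem 4.54]{K3}.
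\end{proof}

\section{Proof of Theorem \ref{model}}\label{proof}

We may assume that $Y$ is irreducible. Let $p$ be the relative dimension of $Q$, and $p+e$ that of $Y$. On $B_q$ we have \'etale coordinates $x_i$, with $X_i=x_i^q$ for $i\le r$ and $X_i=x_i$ for $i>r$. Write $dx=dx_1\wedge\cdots\wedge dx_n$. Let $D_q$ be the reduced preimage of $D$, and let $U_q$, $Y_q$ be the pull-backs of $U$, $Y$. Let $Q^\nu$ be the normalization of $Q\times_BB_q$, and let $Q_q$ be a projective resolution of $Q^\nu$. We still write $\tau$ for the induced map $Y_q\dashrightarrow Q_q$.

Fix a non-zero form $\omega\in H^0(Q_q,mK_{Q_q})$. Over the dense open subset of $B_q$ where $Q_q\to B_q$ is smooth, $s=\omega/dx^{\otimes m}$ is a relative pluricanonical form. Put
$$
I(u)=\int_{(Q_q)_u}|s|^{2/m}.
$$
Our main estimate is the following.

\begin{prop}\label{estimate}
For every $b\in B_q$ and $\e>0$ there is a constant $C$ such that, almost everywhere near $b$,
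$$
I\le C\prod_{i=1}^n|x_i-x_i(b)|^{-\e}.
$$
\end{prop}

We first treat general points of $D_q$. This is where the choice of $q$ is used.

\begin{lemma}\label{generic}
Near a general point of any component of $\{x_i=0\}$, $i\le r$, we have $I\le C\big|\log|x_i|\big|^p$.
\end{lemma}

\begin{proof}
Take $i=1$. By generic smoothness of the strata, the preimage in $Q$ of a small neighbourhood of a general point of $\{X_1=0\}$ is covered by finitely many relatively compact charts with coordinates $z_0,\ldots,z_p,x_2,\ldots,x_n$, in which
$$
X_1=z_0^{a_0}\cdots z_k^{a_k},\qquad a_l\mid q .
$$
Over such a chart, $Q^\nu$ is the normalization of $x_1^q=z_0^{a_0}\cdots z_k^{a_k}$. Since $a_l$ divides $q$, the function $x_1$ vanishes to order one along each component of its zero set in $Q^\nu$. Put
$$
\lambda=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_k}{z_k}\wedge dz_{k+1}\wedge\cdots\wedge dz_p .
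$$
Then
$$
dx\wedge\lambda=\frac{a_0}{q}\,x_1\,\frac{dz_0}{z_0}\wedge dx_2\wedge\cdots\wedge dx_n\wedge\lambda
$$
has neither zeros nor poles in codimension one on $Q^\nu$. Hence $\omega=h\,(dx\wedge\lambda)^{\otimes m}$, where $h$ is holomorphic by normality, and so bounded. Thus $|s|^{2/m}\le C|\lambda|^2$.

On a fibre with $x_1\ne0$, the map $(z_1,\ldots,z_p)$ takes each value at most $a_0$ times, and $C^{-1}|x_1|^q\le|z_l|\le C$ for $l\le k$. So the integral of $|\lambda|^2$ is $O(|\log|x_1||^k)$.
\end{proof}

Next we express $I$ as a Hodge norm. Let $\tilde Q$ be a projective resolution of a component of the cyclic cover of $Q_q$ defined by $\omega^{1/m}$. Choose a smooth irreducible variety $\tilde Y$, projective over $U_q$, with a generically finite surjective morphism $\pi:\tilde Y\to Y_q$ and a dominant morphism $\rho:\tilde Y\to\tilde Q$ compatible with $\tau$. It is obtained by resolving a component of the fibre product.

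There is a dense Zariski open $U'\subset U_q$ over which $Q_q$, $\tilde Q$ and $\tilde Y$ are smooth. Over $U'$ the root $\sigma=s^{1/m}$ is a relative holomorphic $p$-form on $\tilde Q$. It is a section of the bundle $E^{p,0}$ of the polarized variation formed by the primitive cohomology groups $H^p_{\rm prim}(\tilde Q_u)$, and $\|\sigma\|^2$ is a positive constant times $I$.

We have no control over the set $U_q\setminus U'$. The next lemma, which is the only place where hypothesis (2) is used, shows that none is needed.

\begin{lemma}\label{bounded}
Let $u_0\in U_q$, and let $\xi_1,\ldots,\xi_j$, $j\ge 0$, be holomorphic vector fields near $u_0$. Then $\|\theta_{\xi_1}\cdots\theta_{\xi_j}\sigma\|$ is bounded on the intersection of $U'$ with a neighbourhood of $u_0$.
\end{lemma}

\begin{proof}
Put $\alpha=\theta_{\xi_1}\cdots\theta_{\xi_j}\sigma$. Fix a K\"ahler form $\chi$ on the quasi-projective variety $Y_q$. All constants below are independent of $u\in U'$ close to $u_0$.

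\textbf{Step 1.} (Boundedness of the root on $Y_q$.)
The map $\tau$ is defined outside a subset of codimension two, so $\tau^*\omega$ is a holomorphic section of $(\Omega_{Y_q}^{n+p})^{\otimes m}$. As $Y_q\to U_q$ is smooth, $dx\wedge\Omega^p_{Y_q}\simeq\Omega^p_{Y_q/U_q}$ is a subbundle of $\Omega_{Y_q}^{n+p}$. The section $\tau^*\omega$ lies in the $m$-th tensor power of this subbundle at general points, hence everywhere. Thus $\tau^*s$ is a holomorphic section of $(\Omega^p_{Y_q/U_q})^{\otimes m}$ on all of $Y_q$.

Over $U'$, the form $\rho^*\sigma$ is the image of a rational section $\sigma'$ of the vector bundle $\pi^*\Omega^p_{Y_q/U_q}$, whose $m$-th tensor power is the pull-back of $\tau^*s$. So $\sigma'$ is holomorphic, and $|\sigma'|_\chi=|\tau^*s|_\chi^{1/m}\circ\pi\le C$ on $\tilde Y_u$.

\textbf{Step 2.} (A bounded representative of $\rho^*\alpha$.)
Lift each $\xi_l$ to a $C^\infty$ vector field of type $(1,0)$ on $Y_q$, over a neighbourhood of $u_0$. Applying $\bar\partial$ along the fibres gives Dolbeault representatives $\kappa_l(u)$ of the Kodaira--Spencer classes of $Y_q$. They are uniformly bounded for $u$ near $u_0$.

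For $u\in U'$, let $\tilde\kappa_l\in H^1(\tilde Y_u,T_{\tilde Y_u})$ be the Kodaira--Spencer class of $\tilde Y$ along $\xi_l$. By functoriality, $d\pi(\tilde\kappa_l)=\pi^*[\kappa_l]$ in $H^1(\tilde Y_u,\pi^*T_{Y_u})$. Denote by $\iota:\pi^*\Omega^a_{Y_u}\to\Omega^a_{\tilde Y_u}$ the natural maps. For $\beta\in H^b(\tilde Y_u,\pi^*\Omega^a_{Y_u})$ we then have
$$
\tilde\kappa_l\,\lrcorner\,\iota(\beta)=\iota\big(\pi^*[\kappa_l]\,\lrcorner\,\beta\big).
$$
The Higgs field is given by contraction with the Kodaira--Spencer class, and it commutes with $\rho^*$. Hence $\rho^*\alpha\in H^{p-j,j}(\tilde Y_u)$ is represented, up to sign, by the $\bar\partial$-closed form
$$
\eta=\iota\big(\pi^*\kappa_1\,\lrcorner\,\cdots\,\lrcorner\,\pi^*\kappa_j\,\lrcorner\,\sigma'\big).
$$
Where $\pi$ is \'etale, $\pi^*\chi$ is a metric and $|\eta|_{\pi^*\chi}\le C$ by Step 1. This locus is dense in $\tilde Y_u$. Indeed, the components of the fibres $\tilde Y_u$, $u\in U'$, form one connected smooth family, so they all have the same positive $\pi^*\chi$-volume.

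\textbf{Step 3.} (The Hodge norm.)
Let $\chi'$ be a K\"ahler form on $\tilde Y_u$, and put $\chi_\delta=\pi^*\chi+\delta\chi'$ for $\delta>0$. Enlarging a metric decreases the pointwise norms of forms, so $|\eta|_{\chi_\delta}\le C$. The $\chi_\delta$-harmonic representative $\eta_\delta$ has the least $L^2$ norm in its Dolbeault class. Therefore
$$
\Big|\int_{\tilde Y_u}\eta_\delta\wedge\bar\eta_\delta\wedge\chi_\delta^e\Big|\le C'\|\eta_\delta\|^2_{L^2(\chi_\delta)}\le C''\int_{\tilde Y_u}\chi_\delta^{p+e},
$$
with $C'$, $C''$ independent of $\delta$ and $u$. The two outer terms depend only on cohomology classes. Letting $\delta\to0$ and using the projection formula, we obtain
$$
c\,\Big|\int_{\tilde Q_u}\alpha\wedge\bar\alpha\Big|\le C''\int_{\tilde Y_u}\pi^*\chi^{p+e},
$$
where $c>0$ is the integral of $\pi^*\chi^e$ over a general fibre of $\rho$. The right-hand side does not depend on $u$. Since $\alpha$ is primitive of pure type, the left-hand side is a fixed positive multiple of $\|\alpha\|^2$.
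\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}]
Replace $x_i$ by $x_i-x_i(b)$. This does not change $dx$, and near $b$ the divisor $D_q$ is a union of coordinate hyperplanes. Let $P$ be a small polydisc centred at $b$, and let $S$ be the union of $P\setminus U'$ and all coordinate hyperplanes. We check the hypothesis of Proposition \ref{hartogs} for $\sigma$.

Near a point of $P\setminus D_q$, all $N_j$ are bounded by Lemma \ref{bounded}. Now take a point of $D_q$, outside a suitable analytic subset $\Sigma$ of codimension at least two in $P$. Near this point $S$ is a single hyperplane $x_i=0$, and Lemma \ref{generic} applies. The fields $x_l\partial/\partial x_l$ have bounded Poincar\'e length there, so the operators $\theta_l$ are bounded by Proposition \ref{hodge}(2). Hence
$$
N_j\le CN_0\le C'\big|\log|x_i|\big|^p ,
$$
and $|x|^\e N_j$ is bounded.

Proposition \ref{hartogs} now shows that $|x|^\e N_0$ is bounded near $b$. Since $N_0$ is a constant multiple of $I$, this is the required estimate.
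\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
By Proposition \ref{mmp}, $Q_q$ has a good minimal model over $B_q$. Let $g:Z\to B_q$ be any such model. As $B_q$ is affine, there is an $m$ such that $mK_Z$ is Cartier and generated by non-zero global sections $\omega_1,\ldots,\omega_l$. Since $Z$ is terminal, they are holomorphic on $Q_q$. Let $I_1,\ldots,I_l$ be their fibre integrals.

Fix $b\in B_q$, centre the coordinates at $b$, and let $H$ be the divisor of $x_1\cdots x_n$ on $Z$. Let $0<c<1$. By Fubini's theorem and Proposition \ref{estimate} with $\e<2-2c$, for a small polydisc $P$ around $b$,
$$
\int_{g^{-1}(P)}\frac{\sum_k|\omega_k|^{2/m}}{|x|^{2c}}=\mathrm{const}\cdot\int_P\frac{\sum_kI_k}{|x|^{2c}}\,|dx|^2<\infty .
$$
Near each point of $Z_b$, one of the $\omega_k$ generates $mK_Z$. Computing the integral on a log resolution, we see that its finiteness means $A_Z(E)>c\ord_EH$ for all $E$ whose centre meets $Z_b$; see \cite[\S3]{K2}. Letting $c\to1$, we find that $(Z,H)$ is log canonical near $Z_b$. Lemma \ref{reduced} completes the proof.
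\end{proof}

\begin{corollary}\label{sections}
In the situation of Theorem \ref{model}, let $b\in B_q$, and let $Q^\circ\subset Q$ be a dense open subset. Then there are a connected \'etale neighbourhood $B'$ of $b$ and a rational map $B'\dashrightarrow Q^\circ$ over $B$.
\end{corollary}

\begin{proof}
Since $g$ is flat and $Z_b$ is reduced, $g$ is smooth at some $z\in Z_b$. Choose an \'etale $B_q$-morphism from a neighbourhood $Z'$ of $z$ to $B_q\times\A^p$ that sends $z$ to $(b,0)$. The locus where $Z'\dashrightarrow Q^\circ$ is undefined maps into a proper closed subset of $B_q\times\A^p$. The maximal ideal of $b$ is an infinite subset of the function field, so there is a morphism $w:B_q\to\A^p$ with $w(b)=0$ whose graph is not contained in this closed subset. Take for $B'$ the component through $z$ of the preimage of the graph in $Z'$.
\end{proof}

\section{Applications}\label{applications}

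\subsection{Algebraic power series}
We now allow $B$ to be defined over $\K$. Fix a point $b\in B$ with $X(b)=0$. It has a unique preimage in $B_q$, which we also call $b$.

\begin{prop}\label{RC}
Let $Y\to U$ be smooth and projective with geometrically connected fibres. Assume that the rational quotient of the geometric generic fibre has a good minimal model, and let $e$ be the relative dimension of the fibration onto this quotient. Then there are $q$ and a connected \'etale neighbourhood $B'$ of $b\in B_q$ such that $Y$ contains a smooth projective geometrically rationally connected subvariety of dimension $e$ defined over $\K(B')$. In particular, if $e=0$, then $Y$ has a point over $\K(B')$.
\end{prop}

\begin{proof}
Let first $\K=\C$. The maximal rationally connected fibration of the generic fibre is defined over $\C(B)$ \cite[IV.5]{K1}. It gives a dominant map $\tau:Y\dashrightarrow Q$ over $B$. By resolution of singularities we may take $Q$ as in Theorem \ref{model}. There are dense open subsets $Y^\circ\subset Y$ and $Q^\circ\subset Q$ such that $\tau:Y^\circ\to Q^\circ$ is smooth and proper with rationally connected fibres. Take the fibre over the $\C(B')$-point of $Q^\circ$ given by Corollary \ref{sections}.

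In general, all the data, including the good minimal model, are defined over a countable algebraically closed subfield $\K_0\subset\K$. Embed $\K_0$ in $\C$. The pointed neighbourhood and the subvariety found over $\C$ spread out over a finitely generated $\K_0$-subalgebra of $\C$. Specializing at a general $\K_0$-point gives the result over $\K_0$, hence over $\K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jung}]
Over the complement of $X_1\cdots X_r=0$, the Stein factorization of $Y$ is finite and \'etale. By the Abhyankar-Jung Theorem, in the form of \cite[XIII, \S5]{SGA}, it splits after a substitution of powers. Passing to the component given by the hypothesis, we may assume that the fibres are geometrically connected. The ring $\K\langle X\rangle$ is the limit of the \'etale neighbourhoods of $0\in\A^n$, so the family descends to some $U\subset B$. Proposition \ref{RC} gives (1).

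Let $n=2$. If $r=0$, then (2) follows from Hensel's lemma. If $r\ge1$, the field $L=\bigcup_q\Frac\K\langle X^{1/q}\rangle$ contains an algebraic closure of $\K(X_1)$, by the Newton--Puiseux Theorem. It has transcendence degree one over this algebraically closed subfield, so it is a union of function fields of curves. A rationally connected variety over such a function field has a point \cite{GHS}. Hence the subvariety in (1) has an $L$-point, and so a point over $\Frac\K\langle X^{1/q}\rangle$ after enlarging $q$. The ring $\K\langle X^{1/q}\rangle[(X_1\cdots X_r)^{-1}]$ is a Dedekind domain, so this point extends to a section.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Approximating $Y$ by algebraic families in $n$ variables would not suffice, because we have no uniform bound on the orders of the resulting solutions. Instead we use Proposition \ref{RC} in a larger number of variables.

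\textbf{Step 1.} As above, after a substitution of powers we may assume that the fibres over the complement of $X_1\cdots X_r=0$ are geometrically connected. We may also assume that $\K$ is countable, since the data involve only countably many of its elements.

\textbf{Step 2.} By Popescu's theorem \cite{Po}, $\K[[X]]$ is a filtered colimit of smooth $\K[X]$-algebras. So there are such an algebra $R$, a $\K[X]$-morphism $R\to\K[[X]]$, and a smooth projective scheme $\mathcal Y$ over $R[(X_1\cdots X_r)^{-1}]$ which induces $Y$ outside $X_1\cdots X_r=0$. Let $b\in\Spec R$ be the image of the closed point. Replace $\Spec R$ by a small connected affine neighbourhood $B$ of $b$. Then $X_1,\ldots,X_n$ can be completed to \'etale coordinates on $B$ vanishing at $b$.

\textbf{Step 3.} The generic fibre of $Y$ is obtained from a fibre of $\mathcal Y$ by a field extension. Hence the fibres of $\mathcal Y$ are geometrically connected. After embedding $\K$ in $\C$ and spreading out, some closed complex fibre of $\mathcal Y$ has a good minimal model. In a smooth projective family over a smooth connected variety, if one fibre has a good minimal model, then the family has a relative one \cite[Theorem 1.2]{HMX}. So the geometric generic fibre of $\mathcal Y$ has a good minimal model, and in particular it is its own rational quotient. Proposition \ref{RC}, with $e=0$, gives a point of $\mathcal Y$ over the function field of an \'etale neighbourhood $B'$ of $b\in B_q$.

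\textbf{Step 4.} The morphism $\Spec\K[[X^{1/q}]]\to B_q$ lifts to $B'$ by Hensel's lemma. Let $u\in B'$ be the image of the generic point. The ring $\cO_{B',u}$ is regular, and $X_1\cdots X_r$ is invertible in it, so $\mathcal Y$ induces a proper scheme over it. By Lemma \ref{LN}, $\mathcal Y$ has a point over the residue field of $u$. This field is contained in $\Frac\K[[X^{1/q}]]$, and we obtain a Puiseux point of $Y$. \qed

\subsection{Forms with monomial discriminant}
In the situation of Corollary \ref{forms}, the equations define a quasi-ordinary subscheme of $\PP^{N-1}$. The canonical bundle of its generic fibre is $\cO(\sum d_i-N)$, which is globally generated. So each geometric component is its own good minimal model, and Theorem \ref{main} applies. Clearing denominators proves Corollary \ref{forms}. \qed

\section{Families over tori}\label{toric}

Let $T=\G_m^a\times\A^c$, with coordinates $t_1,\ldots,t_a,y_1,\ldots,y_c$. Let $T_q\to T$ be obtained by adjoining the $t_i^{1/q}$. A projective family $W\to T$ defines a family $W'$ over $\K\langle X_0,\ldots,X_{a+c}\rangle[(X_0\cdots X_a)^{-1}]$ by the substitution
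$$
t_i=X_i/X_0,\qquad y_j=X_{a+j}/X_0 .
$$
If $W\to T$ is smooth and surjective, a projective closure of $W'$ is quasi-ordinary.

\begin{lemma}\label{cone}
If $W'$ has a Puiseux point, then $W$ has a rational section over some $T_q$.
\end{lemma}

\begin{proof}
Give each $X_i$ weight one. This defines a valuation on the fraction field of $\K[[X_0^{1/q},\ldots,X_a^{1/q},X_{a+1},\ldots,X_{a+c}]]$. It is trivial on $\K(T)$ and has residue field $\K(T_q)$. Apply the valuative criterion of properness.
\end{proof}

Theorems \ref{main} and \ref{jung} therefore have the following global consequences.

\begin{theorem}\label{global}
Let $W\to T$ be smooth and projective with connected fibres.
\begin{enumerate}
\item If the geometric generic fibre has a good minimal model, then $W$ has a rational section over some $T_q$. In particular, for $T=\A^c$ it has a rational section over $T$.
\item Let $\dim T=1$, and assume only that the rational quotient of the geometric generic fibre has a good minimal model. Then $W$ has a section over some $T_q$.
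\end{enumerate}
\end{theorem}

For $T=\A^1$, part (2) is a theorem of Pieloch \cite{Pi}, who needs no hypothesis on minimal models. For $T=\G_m$ he obtains multisections of genus zero under a vanishing condition on the first Chern class.

Lemma \ref{cone} also indicates what is missing for uniruled fibres. If every quasi-ordinary scheme in $n$ variables had a Puiseux point, then every smooth projective family over $\A^{n-1}$ would have a rational section. We do not know this for rationally connected fibres over $\A^2$. Finally, the lemma shows that even nodes cannot be allowed in Theorem \ref{main}.

\begin{ex}
Let $W\subset\PP^1\times\PP^2$ be a very general complex surface of bidegree $(3,4)$. Its fibres over $\PP^1$ are plane quartics with at most one node. By the Noether--Lefschetz theorem, its Picard group is generated by the two hyperplane classes. So every multisection has degree divisible by $4$, and there is no section. The substitution $y=X_1/X_0$ gives a family over $\C[[X_0,X_1]][X_0^{-1}]$ whose generic fibre is a smooth curve of genus $3$, and all of whose fibres have at most one node. By Lemma \ref{cone}, it has no point over $\Frac\C[[X_0^{1/q},X_1]]$ for any $q$.
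\end{ex}

\begin{thebibliography}{BCHM}
\bibitem[Ab]{Ab} S. Abhyankar, On the ramification of algebraic functions, Amer. J. Math. 77 (1955).
\bibitem[AK]{AK} D. Abramovich, K. Karu, Weak semistable reduction in characteristic 0, Invent. Math. 139 (2000).
\bibitem[Am]{Am} F. Ambro, Shokurov's boundary property, J. Differential Geom. 67 (2004).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem[dJO]{dJO} A. J. de Jong, F. Oort, On extending families of curves, J. Algebraic Geom. 6 (1997).
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fu]{Fu} O. Fujino, Direct images of relative pluricanonical bundles, Algebr. Geom. 3 (2016).
\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, Families of rationally connected varieties, J. Amer. Math. Soc. 16 (2003).
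\bibitem[GR]{GR} H. Grauert, R. Remmert, Plurisubharmonische Funktionen in komplexen R\"aumen, Math. Z. 65 (1956).
\bibitem[HMX]{HMX} C. Hacon, J. McKernan, C. Xu, Boundedness of moduli of varieties of general type, J. Eur. Math. Soc. 20 (2018).
\bibitem[HX]{HX} C. Hacon, C. Xu, Existence of log canonical closures, Invent. Math. 192 (2013).
\bibitem[J]{J} H. W. E. Jung, Darstellung der Funktionen eines algebraischen K\"orpers zweier unabh\"angigen Ver\"anderlichen $x,y$ in der Umgebung einer Stelle $x=a$, $y=b$, J. Reine Angew. Math. 133 (1908).
\bibitem[Ka]{Ka} K. Karu, Minimal models and boundedness of stable varieties, J. Algebraic Geom. 9 (2000).
\bibitem[Kw]{Kw} Y. Kawamata, Subadjunction of log canonical divisors II, Amer. J. Math. 120 (1998).
\bibitem[K1]{K1} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[K2]{K2} J. Koll\'ar, Singularities of pairs, Proc. Sympos. Pure Math. 62, Part 1 (1997).
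\bibitem[K3]{K3} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem[LA]{LA} \emph{Log abundance via pluricanonical nonvanishing}, preprint, arXiv:2612.25116.
\bibitem[O]{O} OpenAI, Log abundance in characteristic zero, preprint, September 2026, github.com/openai/math.
\bibitem[PR]{PR} A. Parusi\'nski, G. Rond, The Abhyankar-Jung Theorem, J. Algebra 365 (2012), arXiv:1103.2559.
\bibitem[Pi]{Pi} A. Pieloch, Sections and unirulings of families over $\PP^1$, arXiv:2110.09494.
\bibitem[PS]{PS} M. Popa, C. Schnell, Viehweg's hyperbolicity conjecture for families with maximal variation, Invent. Math. 208 (2017).
\bibitem[PTW]{PTW} M. Popa, B. Taji, L. Wu, Brody hyperbolicity of base spaces of certain families of varieties, Algebra Number Theory 13 (2019).
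\bibitem[Po]{Po} D. Popescu, General N\'eron desingularization and approximation, Nagoya Math. J. 104 (1986).
\bibitem[Sc]{Sc} W. Schmid, Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973).
\bibitem[SGA1]{SGA} A. Grothendieck, M. Raynaud, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem[VZ]{VZ} E. Viehweg, K. Zuo, On the isotriviality of families of projective manifolds over curves, J. Algebraic Geom. 10 (2001).
\end{thebibliography}

\end{document}
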